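\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ind}{\mathrm{ind}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{questions}[theorem]{Questions}

\title{A relative approach to the strong Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the kernel of the maximal assembly map of a relatively hyperbolic group is generated by the kernels for its peripheral subgroups. This holds integrally, for each fixed coefficient algebra, and with no hypothesis on the peripheral subgroups. In particular, the strong Novikov conjecture passes from the peripheral subgroups to the whole group. The same method applies to actions on finite dimensional CAT(0) cube complexes, and proves the conjecture for Sapir's closed aspherical manifolds whose fundamental groups contain expanders. We also give a version for the reduced assembly map.
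\end{abstract}

\maketitle

\section{Introduction}

For a countable group $G$ and a $G$-$C^*$-algebra $A$ there are assembly maps
$$\mu^\tau_{G,A}\colon K^{\mathrm{top}}_*(G;A)\to K_*(A\rtimes_\tau G),\qquad \tau\in\{\max,r\}.$$
Following Ramras, Willett and Yu \cite{RWY}, by the \emph{strong Novikov conjecture} we mean the statement that $\mu^{\max}_{G,\C}$ is rationally injective. If $G$ is torsion free, the domain of this map is $K_*(BG)$. The reduced version of the conjecture has recently been disproved \cite{OAI1}, and so has the maximal version for metric spaces \cite{OAI2}. As far as we know, the maximal version for groups is open.

It is therefore natural to ask which constructions preserve the conjecture. Direct limits do; see for example \cite[Section 10]{Yu}. The paper \cite{RWY} proves the conjecture for groups with enough families of finite dimensional representations, shows that this class is closed under free products, and asks about amalgams. Here we study the conjecture itself, for a group that is built out of subgroups in a negatively or non-positively curved way.

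The usual method is to prove a permanence theorem for some stronger property. Exactness passes from peripheral subgroups to relatively hyperbolic groups \cite{Oz}, and so does coarse embeddability in Hilbert space \cite{DG}. So does the coarse Baum--Connes conjecture, under finiteness assumptions \cite{FO}. These stronger properties fail for groups containing expanders, and the theorems then give no information. Our main result needs no assumption on the subgroups.

To state it, write $G_s$ for the stabilizer of a point $s$ in a $G$-set $S$, and $\ind$ for the map on $K^{\mathrm{top}}_*$ induced by the inclusion of a subgroup. In Section \ref{amsec} we define what it means for $S$ to be \emph{amenable at infinity}. Examples are the vertices of the fine hyperbolic graph of a relatively hyperbolic group, and the vertices of a finite dimensional CAT(0) cube complex.

\begin{theorem}\label{main}
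Let $S$ be a $G$-set that is amenable at infinity. Suppose that $G_s\cap G_{s'}$ is a-T-menable whenever $s\neq s'$. Then for every separable $G$-$C^*$-algebra $A$,
$$\ker\mu^{\max}_{G,A}=\sum_{s\in S}\ind\big(\ker\mu^{\max}_{G_s,A}\big).$$
\end{theorem}

The coefficient algebra is the same on the two sides, so the theorem applies to the conjecture without coefficients.

\begin{corollary}\label{relhyp}
Let $G$ be hyperbolic relative to $H_1,\dots,H_k$. Then $\ker\mu^{\max}_{G,A}$ is generated by the images of the groups $\ker\mu^{\max}_{H_i,A}$. In particular, if each $H_i$ satisfies the strong Novikov conjecture, then so does $G$.
\end{corollary}

\begin{corollary}\label{davis}
Let $\pi$ have a finite classifying space, and let $M$ be a closed aspherical manifold obtained from $\pi$ by Davis's reflection group trick. If $\pi$ satisfies the strong Novikov conjecture, then so does $\pi_1(M)$. This applies whenever $B\pi$ is two dimensional, and so to Sapir's manifolds \cite{Sa}, whose fundamental groups contain expanders.
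\end{corollary}

If all coefficients are allowed, we can weaken the hypothesis on intersections and also treat the reduced map.

\begin{theorem}\label{coeff}
Fix $\tau\in\{\max,r\}$. Let $S$ be a $G$-set that is amenable at infinity, and suppose that $G_s\cap G_{s'}$ coarsely embeds in Hilbert space whenever $s\neq s'$. If $\mu^\tau_{G_s,B}$ is injective for all $s$ and all separable $G_s$-algebras $B$, then $\mu^\tau_{G,A}$ is injective for all separable $G$-algebras $A$.
\end{theorem}

The idea is as follows. Amenability at infinity gives almost equivariant maps from a compact convex $G$-space $X$ to the unit sphere of $\ell^2(S)$. We centre an infinite dimensional Bott element at twice these unit vectors, so that it is supported away from the origin. A non-zero vector in $\ell^2(S)$ has a non-zero coordinate. The support is thus covered by open sets indexed by $S$, and their overlaps only involve intersections of stabilizers. A Mayer--Vietoris argument moves any element of the kernel into the stabilizers, with enlarged coefficients. For Theorem \ref{main} we then remove the extra coefficients, using a Dirac element and a fixed point of $G_s$ in $X$.

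The main precursor is Higson's proof of injectivity for groups that act amenably on a compact space \cite{Hi}, which is the case $S=G$. Replacing a compact space by its space of probability measures is his idea. The Bott and Dirac elements are due to Higson, Kasparov and Trout \cite{HKT,HK}. Using a Bott element without a Dirac element on the analytic side, as we do for Theorem \ref{coeff}, follows \cite{KY,GWY}. The geometric input comes from \cite{Oz,BCGNW,GN}, and Bartels \cite{Ba} proved a permanence theorem of the same type for the Farrell--Jones conjecture. For trees, both of our theorems also follow from Pimsner's exact sequence and the argument of \cite{Hi}. No such sequence is available for relatively hyperbolic groups, which can have property (T).

These are permanence theorems. They do not prove or disprove the strong Novikov conjecture in general.

\subsection*{Outline of the paper}
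Section \ref{exsec} proves an excision result for the kernel of assembly. It is arranged so that reduced crossed products need not be exact. Section \ref{amsec} introduces amenability at infinity and gives the examples. Section \ref{bottsec} constructs the Bott element and proves the results above. Appendix \ref{app} contains a standard convexity argument.

\section{Assembly and excision in analytic $K$-theory}\label{exsec}

All groups and $G$-sets are countable. Algebras are separable and ungraded, ideals and spans are closed, and tensor products are spatial. We fix $G$ and $\tau$, and usually omit $\tau$ from the notation.

Let $D\in KK^G(P,\C)$ be a Dirac morphism in the sense of Meyer and Nest \cite{MN}. For a subgroup $H\leq G$ and an $H$-algebra $B$, put
$$F_H(B)=K_*(B\rtimes H),\qquad T_H(B)=F_H(P\otimes B).$$
We use the following standard facts.

\begin{itemize}
\item[(K1)] The group $T_H(B)$ is $K^{\mathrm{top}}_*(H;B)$, for either choice of $\tau$, and $D$ induces the assembly map $\mu_{H,B}\colon T_H(B)\to F_H(B)$. An equivariant $*$-homomorphism that is an equivariant homotopy equivalence for each finite subgroup induces an isomorphism on $T_H$ \cite{MN}.

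\item[(K2)] Consider two functors on $G$-algebras, each of the form $B\mapsto F_H(E\otimes B)$ for some subgroup $H$ and $H$-algebra $E$. If a transformation between them is natural for equivariant $*$-homomorphisms, then it is natural for $KK^G$-morphisms \cite{Th,Me}. It therefore commutes with assembly. An example is the map $\ind$ induced by $B\rtimes H\to B\rtimes G$.

\item[(K3)] Suppose that $G$ permutes the summands of $\bigoplus_{\sigma\in\Sigma}B_\sigma$ according to an action on $\Sigma$. By Green's imprimitivity theorem, $\ind$ identifies $\bigoplus F_{G_\sigma}(B_\sigma)$, summed over orbit representatives, with $F_G(\bigoplus B_\sigma)$. The same holds for $T$. Both functors commute with increasing unions of invariant ideals.
\end{itemize}

\begin{definition}
An \emph{invariant family} in a $G$-algebra $B$ is a family of ideals $(B_\sigma)_{\sigma\in\Sigma}$, indexed by a $G$-set, with $gB_\sigma=B_{g\sigma}$. It has \emph{finite multiplicity} if, for some $N$, any $N+1$ members with distinct indices have zero intersection.
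\end{definition}

Recall that the intersection of two ideals equals their product. Put $\K=\K(\ell^2\Sigma)$. An invariant family gives an equivariant $*$-homomorphism
$$\iota\colon\bigoplus_\sigma B_\sigma\to B\otimes\K,\qquad (b_\sigma)\mapsto\sum_\sigma b_\sigma\otimes e_{\sigma\sigma}.$$
We identify $B\otimes\K$ with $B$ in $KK^G$. The rank one projection $e_{\sigma\sigma}$ is fixed by $G_\sigma$. Hence on the summand $F_{G_\sigma}(B_\sigma)$ from (K3), the map $\iota_*$ is the inclusion $B_\sigma\to B$ followed by $\ind$. The same is true for $T$.

\begin{lemma}\label{excision}
Let $B$ be spanned by an invariant family $(B_\sigma)$. Let $I$ be an invariant ideal that contains $B_\sigma\cap B_{\sigma'}$ whenever $\sigma\neq\sigma'$. Put $C=\bigoplus B_\sigma$ and $C'=\bigoplus(B_\sigma\cap I)$. For $h=T_G$ and for $h=F_G$ there is a long exact sequence
$$\cdots\to h(C')\to h(C)\oplus h(I)\to h(B)\xrightarrow{\ \partial\ }h(C')\to\cdots,$$
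with $\partial$ of degree one. These sequences are compatible with assembly.
\end{lemma}

\begin{proof}
The map $\iota$ sends $C'$ into $I\otimes\K$. It therefore induces a map from the mapping cone of $C'\to C$ to the mapping cone of $I\otimes\K\to B\otimes\K$. Mapping cone sequences are compatible with assembly, so it is enough to show that this map of cones is an isomorphism on $h$. The hypotheses are preserved by tensoring with $P$, so we may take $h=F_G$. We must then show that
$$\bar\iota\colon\frac{C\rtimes G}{C'\rtimes G}\longrightarrow Q:=\frac{(B\otimes\K)\rtimes G}{(I\otimes\K)\rtimes G}$$
is an isomorphism on $K$-theory.

The images $\bar B_\sigma$ of the $B_\sigma$ in $B/I$ are mutually orthogonal, and they span. Let $1_\sigma$ be the central multiplier projection onto $\bar B_\sigma$. Then $q=\sum_\sigma 1_\sigma\otimes e_{\sigma\sigma}$ is an invariant full projection in the multiplier algebra of $(B/I)\otimes\K$. The corner that it cuts out is $\bigoplus\bar B_\sigma\otimes e_{\sigma\sigma}\cong C/C'$. The algebra $Q$ is a completion of the algebraic crossed product of $(B/I)\otimes\K$, so $q$ is also a full multiplier projection of $Q$. The image of $\bar\iota$ is $qQq$.

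It remains to see that $\bar\iota$ is injective. For $\tau=\max$ this holds because the maximal crossed product is exact and commutes with taking invariant corners. For $\tau=r$, the map $\iota\rtimes G$ is isometric. Suppose that it sends $c$ into $(I\otimes\K)\rtimes G$. Let $(e_n)$ be an approximate unit for $I$, acting diagonally on $C$. Then $\iota(e_nc)=(e_n\otimes1)\iota(c)$ converges to $\iota(c)$, so $e_nc\to c$. As $e_nc\in C'\rtimes G$, we get $c\in C'\rtimes G$.
\end{proof}

\begin{definition}
Let $X$ be a compact metrizable $G$-space. A subgroup $H\leq G$ is \emph{good over $X$} if $\mu_{H,B}$ is bijective for every $H$-$C(X)$-algebra $B$.
\end{definition}

An $H$-invariant ideal in an $H$-$C(X)$-algebra is again an $H$-$C(X)$-algebra.

\begin{lemma}\label{bijective}
Let $B$ be a $G$-$C(X)$-algebra spanned by an invariant family $(B_\sigma)_{\sigma\in\Sigma}$ of finite multiplicity. Suppose that the setwise stabilizer of each non-empty finite subset of $\Sigma$ is good over $X$. Then $\mu_{G,B}$ is bijective.
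\end{lemma}

\begin{proof}
For a finite set $\Lambda\subseteq\Sigma$ put $B_\Lambda=\bigcap_{\sigma\in\Lambda}B_\sigma$. Let $I_k$ be the span of the $B_\Lambda$ with $|\Lambda|=k$. Then $I_1=B$, and $I_k=0$ for large $k$. Lemma \ref{excision} applies to the algebra $I_k$, the family $(B_\Lambda)_{|\Lambda|=k}$ and the ideal $I_{k+1}$. By (K3), assembly is bijective for the two direct sums that occur. The result follows by descending induction on $k$ and the five lemma.
\end{proof}

\begin{proposition}\label{kernel}
Let $S$ be a $G$-set. Suppose that every subgroup that preserves a finite subset of $S$ with at least two elements is good over $X$. Let $B$ be a $G$-$C(X)$-algebra that is the closure of an increasing union of ideals, each spanned by an invariant family of finite multiplicity indexed by $S$. Then
$$\ker\mu_{G,B}=\sum_{s\in S}\ind\big(\ker\mu_{G_s,B}\big).$$
\end{proposition}

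\begin{proof}
The right side is contained in the left by (K2). For the converse, (K3) allows us to assume that $B$ itself is spanned by such a family $(B_s)$. Let $I$ be the span of the ideals $B_s\cap B_{s'}$ with $s\neq s'$, and use the notation of Lemma \ref{excision}.

The ideals $B_s\cap B_{s'}$ form an invariant family of finite multiplicity, indexed by the two-element subsets of $S$. So $\mu_{G,I}$ is bijective by Lemma \ref{bijective}. For fixed $s$, the ideal $B_s\cap I$ is spanned by the $G_s$-invariant family $(B_s\cap B_{s'})_{s'\neq s}$. Lemma \ref{bijective}, applied to $G_s$, and (K3) show that $\mu_{G,C'}$ is bijective too.

Let $x\in\ker\mu_{G,B}$. Then $\mu(\partial x)=0$, so $\partial x=0$. Hence $x$ is the image of some $(u,w)\in T_G(C)\oplus T_G(I)$. The pair $(\mu u,\mu w)$ maps to zero in $F_G(B)$, so it comes from $F_G(C')=\mu(T_G(C'))$. After subtracting an element in the image of $T_G(C')$, we may assume that $\mu u=0$ and $\mu w=0$. Then $w=0$, and so $x=\iota_*(u)$ with $u\in\ker\mu_{G,C}$. By (K3), $u$ is a finite sum of elements of the groups $\ker\mu_{G_s,B_s}$. The description of $\iota_*$ given above completes the proof.
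\end{proof}

\section{Sets that are amenable at infinity}\label{amsec}

Write $\Prob(S)\subseteq\ell^1(S)$ for the probability measures on a countable set $S$, with the norm topology.

\begin{definition}\label{amdef}
A $G$-set $S$ is \emph{amenable at infinity} if there are a compact metrizable $G$-space $Z$, a $G$-map $S\to Z$, and Borel maps $\zeta_n\colon Z\to\Prob(S)$ such that
$$\lim_{n\to\infty}\|g\zeta_n(z)-\zeta_n(gz)\|_1=0\qquad\text{for all }g\in G,\ z\in Z.$$
\end{definition}

For $S=G$ this is equivalent to exactness of $G$. In general it puts no restriction on the stabilizers: a single point is amenable at infinity for every group.

\begin{example}\label{hypex}
Let $G$ be hyperbolic relative to $H_1,\dots,H_k$. In Bowditch's formulation \cite{Bo}, $G$ acts on a connected fine hyperbolic graph, with finite edge stabilizers and finitely many orbits of edges. Each vertex stabilizer is finite or conjugate to some $H_i$.

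Let $S$ be the vertex set. The union $Z$ of $S$ and the Gromov boundary has a natural compact metrizable topology \cite{Bo}. Ozawa \cite{Oz} constructs Borel maps $\zeta_n$ as in Definition \ref{amdef}. At a boundary point they are averages along geodesic rays to that point, and at a vertex $s$ one takes $\delta_s$. Thus $S$ is amenable at infinity.

By fineness, two vertices are joined by only finitely many geodesics. So for $s\neq s'$ the group $G_s\cap G_{s'}$ virtually fixes an edge, and is finite.
\end{example}

\begin{example}\label{cubeex}
Let $G$ act on a countable finite dimensional CAT(0) cube complex, which need not be locally finite. Let $S$ be the vertex set and $Z$ the Roller compactification.

The normalized weight functions of \cite{BCGNW} are measures $\zeta_n(s,z)\in\Prob(S)$ that depend equivariantly on $(s,z)\in S\times Z$. For fixed $s,s'$ they satisfy $\|\zeta_n(s,z)-\zeta_n(s',z)\|_1\to0$. They are Borel in $z$ by \cite{GN}. Fixing $s$, we see that $S$ is amenable at infinity.

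Again two vertices are joined by finitely many combinatorial geodesics. So for $s\neq s'$ the group $G_s\cap G_{s'}$ virtually fixes an edge.
\end{example}

Being a-T-menable and being coarsely embeddable both pass to subgroups and to finite index supergroups. Theorems \ref{main} and \ref{coeff} therefore apply to cube complexes whose edge stabilizers have the respective property.

The next lemma provides the space over which we work.

\begin{lemma}\label{space}
Under the hypotheses of Theorem \ref{main} or of Theorem \ref{coeff}, there is a compact metrizable $G$-space $X$ with the following properties.
\begin{enumerate}
\item For all $H\leq G$ and all $H$-algebras $B$, the inclusion $i\colon B\to C(X)\otimes B$ induces an isomorphism on $T_H$.
\item There is a norm continuous map $(t,x)\mapsto\xi_t(x)$ from $[1,\infty)\times X$ to the unit sphere of the real Hilbert space $\ell^2(S)$ such that, for all $g\in G$,
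$$\lim_{t\to\infty}\ \sup_{x\in X}\|g\xi_t(x)-\xi_t(gx)\|=0.$$
\item Every subgroup that preserves a finite subset of $S$ with at least two elements is good over $X$.
\end{enumerate}
Under the hypotheses of Theorem \ref{main} we can also arrange that
\begin{enumerate}
\item[(4)] each $G_s$ fixes a point of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $X$ to be the space of probability measures, with the weak-$*$ topology, on a product $Z\times Y$. Here $Z$ is as in Definition \ref{amdef}, and $Y$ is a compact metrizable $G$-space to be chosen.

A finite subgroup fixes a point of the convex set $X$, and so $X$ is equivariantly contractible for that subgroup. Thus (1) follows from (K1).

By Lemma \ref{borel}, we may assume that the maps $\zeta_n$ are continuous and that the convergence in Definition \ref{amdef} is uniform in $z$. Integrating over the $Z$ coordinate gives maps $X\to\Prob(S)$ with the same properties. Interpolate linearly between consecutive values of $n$, and take pointwise square roots. Since $\|\sqrt p-\sqrt q\|_2^2\leq\|p-q\|_1$, this gives (2).

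Let $\Lambda\subseteq S$ be finite with $|\Lambda|\geq2$, and let $H_\Lambda$ be its setwise stabilizer. A finite index subgroup of $H_\Lambda$ lies in some $G_s\cap G_{s'}$ with $s\neq s'$.

In the case of Theorem \ref{main}, every subgroup of $H_\Lambda$ is a-T-menable. Assembly is then bijective for all coefficients by the Higson--Kasparov theorem \cite{HK}, which gives (3). We take $Y$ to be a point. The Dirac measure at the image of $s$ in $Z$ gives (4).

In the case of Theorem \ref{coeff}, the group $H_\Lambda$ coarsely embeds in Hilbert space. By \cite{STY}, there is a compact metrizable $H_\Lambda$-space $Y_\Lambda$ such that $Y_\Lambda\rtimes H_\Lambda$ has a continuous proper function of negative type. Let $Y$ be the product, over the countably many $\Lambda$, of the coinduced $G$-spaces $\mathrm{Map}_{H_\Lambda}(G,Y_\Lambda)$. Evaluation at the identity is an $H_\Lambda$-map $Y\to Y_\Lambda$. Pulling back and integrating, we get a continuous proper function of negative type on $X\rtimes H$ for each $H\leq H_\Lambda$. By Tu's theorem \cite{Tu}, assembly for this groupoid is bijective for all coefficients and both choices of $\tau$. By \cite{CEO} it agrees with assembly for $H$. This gives (3).
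\end{proof}

\section{Bott elements and analytic assembly}\label{bottsec}

Let $V$ be the real Hilbert space $\ell^2(S)$, with the permutation action of $G$. Let $\A$ be the $C^*$-algebra of $V$ defined in \cite{HKT,HK}. It is a separable nuclear $G$-algebra, and we forget its grading. Give $\Omega=V\times[0,\infty)$ the weakest topology for which the functions $(v,r)\mapsto\langle v,w\rangle$, for $w\in V$, and $(v,r)\mapsto\|v\|^2+r^2$ are continuous. This space is locally compact. We need the following facts from \cite[Sections 4--6]{HK}.

\begin{itemize}
\item[(B1)] The algebra $\A$ is a $G$-$C_0(\Omega)$-algebra, with $C_0(\Omega)$ contained in its centre.

\item[(B2)] For each $\xi\in V$ there is a $*$-homomorphism $\beta_\xi\colon C_0(\R)\to\A$, the Bott map centred at $\xi$, and $g\circ\beta_\xi=\beta_{g\xi}$. For fixed $f$, the element $\beta_\xi(f)$ is uniformly norm continuous in $\xi$. If $f(y)=h(y^2)$, then $\beta_\xi(f)$ is the central function $(v,r)\mapsto h(\|v-\xi\|^2+r^2)$.

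\item[(B3)] The equivariant map $\beta_0$ has a left inverse $\alpha$ in equivariant $E$-theory.
\end{itemize}

The continuity in (B2) is the resolvent identity: two Bott operators differ by Clifford multiplication by the difference of their centres.

We restrict the maps $\beta_\xi$ to $C_0(-1,1)$, whose inclusion in $C_0(\R)$ is a homotopy equivalence. Put $\mathrm{S}A=C_0(-1,1)\otimes A$. Suspension only shifts degrees, so we may prove the theorems with $\mathrm{S}A$ in place of $A$. With $X$ as in Lemma \ref{space}, define an equivariant $*$-homomorphism
$$\Theta\colon\mathrm{S}A\to C(X)\otimes\A\otimes A,\qquad f\otimes a\mapsto1\otimes\beta_0(f)\otimes a.$$

Equivariant $E$-theory acts on maximal crossed products, and so on $T_H$ and, when $\tau=\max$, on $F_H$. This action commutes with $\ind$ and, by (K2), with assembly. By (B3),
\begin{equation}\label{left}
\alpha_*\circ\Theta_*=i_*\colon T_G(\mathrm{S}A)\to T_G(C(X)\otimes\mathrm{S}A).
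\end{equation}
In particular $\Theta_*$ is injective on $T_G$, by Lemma \ref{space}(1).

\begin{proposition}\label{bott}
Assume the hypotheses of Theorem \ref{main} or of Theorem \ref{coeff}, and put $B=C(X)\otimes\A\otimes A$. Then
$$\Theta_*\big(\ker\mu_{G,\mathrm{S}A}\big)\subseteq\sum_{s\in S}\ind\big(\ker\mu_{G_s,B}\big).$$
\end{proposition}

\begin{proof}
Let $J$ be the invariant ideal of $\A$ that corresponds to the open set $\{v\neq0\}\subseteq\Omega$, and put $E=C(X)\otimes J$. We first factor $\Theta_*$ through $E\otimes A$.

Suppose that $\|\xi\|=2$ and $f\in C_0(-1,1)$. Define $h$ by $h(y^2)=|f(y)|^2+|f(-y)|^2$. By (B2), the element $\beta_\xi(f)^*\beta_\xi(f)$ is dominated by the central function $h(\|v-\xi\|^2+r^2)$, which vanishes where $v=0$. So $\beta_\xi(f)\in J$. We thus get a continuous family of $*$-homomorphisms
$$b_t\colon C_0(-1,1)\to E,\qquad b_t(f)(x)=\beta_{2\xi_t(x)}(f).$$
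By (B2) and Lemma \ref{space}(2), $\|g\,b_t(f)-b_t(f)\|\to0$ for all $g$ and $f$.

Let $A'$ be any $G$-algebra. Both $E$ and $A'\rtimes G$ act as multipliers of $(E\otimes A')\rtimes G$, and their products lie in this crossed product. For $a\in A'$ and $g\in G$,
$$[b_t(f),au_g]=a\,\big(b_t(f)-g\,b_t(f)\big)\,u_g\longrightarrow0.$$
Since $C_0(-1,1)$ is nuclear, the formula $f\otimes c\mapsto b_t(f)c$ defines an asymptotic morphism from $\mathrm{S}A'\rtimes G$ to $(E\otimes A')\rtimes G$. This holds for both choices of $\tau$. The induced map
$$b\colon F_G(\mathrm{S}A')\to F_G(E\otimes A')$$
is natural in $A'$. Taking $A'=A$ and $A'=P\otimes A$ gives maps on $F_G$ and on $T_G$. They commute with assembly by (K2).

Let $j\colon E\otimes A\to B$ be the inclusion. Replacing $2\xi_t$ by $2\lambda\xi_t$, for $\lambda\in[0,1]$, gives a homotopy of asymptotic morphisms. It shows that $j_*\circ b=\Theta_*$.

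It now suffices to check that Proposition \ref{kernel} applies to $E\otimes A$. The condition on subgroups is Lemma \ref{space}(3). For $n\geq1$ and $s\in S$, consider the open set
$$U_{n,s}=\{(v,r)\in\Omega:\ \|v\|^2+r^2<n,\ \ |v(s)|>1/n\}.$$
We have $gU_{n,s}=U_{n,gs}$. For fixed $n$, a point lies in fewer than $n^3$ of these sets. The sets $\bigcup_sU_{n,s}$ increase with $n$, and their union is $\{v\neq0\}$. The corresponding ideals of $E\otimes A$ are therefore as required.

So if $x\in\ker\mu_{G,\mathrm{S}A}$, then $b(x)$ is a finite sum of elements induced from the groups $\ker\mu_{G_s,E\otimes A}$. Applying $j_*$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coeff}]
The groups $\ker\mu_{G_s,B}$ in Proposition \ref{bott} are zero by hypothesis, and $\Theta_*$ is injective on $T_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\tau=\max$. The right side of the formula is contained in the left by (K2). Conversely, let $x\in\ker\mu_{G,\mathrm{S}A}$. By Proposition \ref{bott} we can write $\Theta_*(x)=\sum_s\ind(y_s)$, a finite sum with $y_s\in\ker\mu_{G_s,B}$. Put
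$$z_s=\alpha_*(y_s)\in T_{G_s}(C(X)\otimes\mathrm{S}A).$$
As $\alpha_*$ commutes with maximal assembly, $\mu(z_s)=0$. By \eqref{left}, $i_*(x)=\sum_s\ind(z_s)$.

By Lemma \ref{space}(4), $G_s$ fixes a point of $X$. Evaluation there is a $G_s$-equivariant left inverse $e_s$ of $i$. As $i_*$ is bijective on $T_{G_s}$, we have $z_s=i_*(x_s)$, where $x_s=(e_s)_*(z_s)$. Naturality of assembly gives $x_s\in\ker\mu_{G_s,\mathrm{S}A}$. Finally,
$$i_*(x)=\sum_s\ind\big(i_*x_s\big)=i_*\Big(\sum_s\ind(x_s)\Big),$$
and $i_*$ is injective on $T_G$. Hence $x=\sum_s\ind(x_s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{relhyp}]
Apply Theorem \ref{main} to Example \ref{hypex}. Assembly is injective for finite groups, and conjugate subgroups contribute the same subgroup of $K^{\mathrm{top}}_*(G;A)$. If the kernel for each $H_i$ is a torsion group, then so is the kernel for $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{davis}]
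We recall the construction from \cite[Section 11.1]{Da}. One takes a compact aspherical manifold $N$ with boundary, with $\pi_1(N)=\pi$, and a flag triangulation $L$ of $\partial N$. Let $\widetilde L$ be the preimage of $L$ in the universal cover of $N$. Let $W$ and $\widetilde W$ be the right-angled Coxeter groups of $L$ and $\widetilde L$. Then $\pi_1(M)$ is the preimage of a torsion free finite index subgroup of $W$ under the natural map $\widetilde W\rtimes\pi\to W$, which is trivial on $\pi$.

The group $\widetilde W\rtimes\pi$ acts on the Davis complex of $\widetilde W$. This is a countable CAT(0) cube complex of dimension $\dim L+1$. The vertex stabilizers are the conjugates of $\pi$, and they all lie in $\pi_1(M)$. The edge stabilizers are finite, since $\pi$ acts freely on the vertices of $\widetilde L$. Theorem \ref{main} and Example \ref{cubeex} show that the kernel of assembly for $\pi_1(M)$ is generated by images of the kernel for $\pi$. This proves the first statement.

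Hanke and Schick \cite{HS} showed that a class in $K_*(B\pi)$ has rationally non-zero image under maximal assembly if its Chern character pairs non-trivially with the subring generated by $H^{\leq2}(B\pi;\mathbb{Q})$. If $B\pi$ is two dimensional, this covers every class of infinite order. Sapir's manifolds are obtained by the reflection group trick from a group that has a finite aspherical presentation and contains expanders \cite{Sa}.
\end{proof}

\subsection*{Closing remarks}

Our proofs leave two points open.

\begin{questions}\leavevmode
\begin{itemize}
\item Does Theorem \ref{main} hold for the reduced assembly map? We used the maximal crossed product only in order to apply $\alpha$ to the classes $y_s$.
\item Can the hypothesis on $G_s\cap G_{s'}$ be removed from Theorem \ref{coeff} when $\tau=\max$? The first case to consider is $G=N\rtimes\Z$ acting on $S=\Z$.
\end{itemize}
\end{questions}

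\appendix

\section{From Borel maps to continuous maps}\label{app}

The following argument is standard in the theory of amenable actions; compare \cite{Oz}.

\begin{lemma}\label{borel}
Let $Z$ and $\zeta_n$ be as in Definition \ref{amdef}. For every finite set $\Phi\subseteq G$ and every $\varepsilon>0$, there is a continuous map $\zeta\colon Z\to\Prob(S)$ such that
$$d_\zeta(z):=\sum_{g\in\Phi}\|g\zeta(z)-\zeta(gz)\|_1<\varepsilon\qquad\text{for all }z\in Z.$$
\end{lemma}

\begin{proof}
Suppose not. Consider the set of $h\in C(Z,\R)$ such that $h\geq d_\zeta$ for some continuous $\zeta$. It is convex, because $d_\zeta$ is convex in $\zeta$. It is disjoint from the open convex set $\{h:h<\varepsilon\}$. By the Hahn--Banach theorem there is a probability measure $m$ on $Z$ with $\int d_\zeta\,dm\geq\varepsilon$ for all continuous $\zeta$.

By dominated convergence, $\int d_{\zeta_n}\,dm<\varepsilon/2$ for some $n$. Put $m'=m+\sum_{g\in\Phi}g_*m$. By Lusin's theorem, $\zeta_n$ is continuous on a compact set whose complement has arbitrarily small $m'$-measure. As $\Prob(S)$ is convex, Dugundji's theorem extends this restriction to a continuous map $\zeta\colon Z\to\Prob(S)$. If the complement is small enough, then $\int d_\zeta\,dm<\varepsilon$. This is a contradiction.
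\end{proof}

\end{document}
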